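# Edrei's theorem in characteristic $p$ and the Brauer characters of $GL_\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the power series $H$ such that $H(z_1)\cdots H(z_n)$ is, for every $n$, a non-negative combination of irreducible characters of $GL_n$ in characteristic $p$. They factor uniquely as $\prod_r U_r(z^{p^r})$, where the $U_r$ are explicit entire functions. This gives all extreme polynomial Brauer characters of $GL_\infty$, and all extreme rational ones that are holomorphic on the whole complex torus.

## 1 Introduction

Let $H(z)$ be a real power series with constant term 1, and expand $H(z_1)\cdots H(z_n)$ in the irreducible characters of $GL_n(\mathbf C)$. By work of Aissen, Schoenberg and Whitney [ASW], completed by Edrei [E1], the coefficients are non-negative for all $n$ if and only if
$$H(z)=e^{\gamma z}\prod_i\frac{1+\beta_iz}{1-\alpha_iz},\qquad \alpha_i,\beta_i,\gamma\ge0,\quad \sum_i(\alpha_i+\beta_i)<\infty .$$
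This result and its two-sided version [E2] describe the extreme characters of the infinite unitary group, or equivalently the boundary of the Gelfand–Tsetlin graph [Vo, VK, Bo]. Other proofs are given in [OO, BO, Pe]. By Schur–Weyl duality, the one-sided statement is equivalent to Thoma's theorem for the infinite symmetric group [Th].

Now replace $\mathbf C$ by an algebraically closed field of characteristic $p>0$. The same question makes sense, although there is no closed formula for the irreducible characters or their branching rule. As far as we know, it has not been answered. We solve it for every prime $p$. The solutions are the products
$$H(z)=U_0(z)\,U_1(z^p)\,U_2(z^{p^2})\cdots,\qquad U_r(z)=e^{\gamma_rz}\prod_iE_{\xi_{r,i}}(\beta_{r,i}z),$$
where the $E_\xi$ are explicit polynomials indexed by $\xi\in\mathbf Z[1/p]\cap[0,1-1/p)$. The factorization is unique (Theorem 2.3).

This is a counterpart for $GL_\infty$ of Steinberg's tensor product theorem. In contrast with characteristic 0, the problem is not equivalent to one about symmetric groups, which only detect the factor $U_0$. Moreover $H$ may diverge, and an extreme character need not be analytic.

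The proof has four steps.

1. The Hurwitz determinants attached to $H$ are values of projective characters of symmetric groups. This gives a meromorphic continuation of $H$ up to a series in $z^p$.
2. The decomposition numbers of RoCK blocks produce new positive series from $H$.
3. Their zeros determine those of $H$, which yields a recursion on each circle.
4. We show that $U_0$ can be divided out, by comparing the Steinberg components of $e^{\gamma z}H$ for two values of $\gamma$.

Several ingredients come from earlier work. The polynomials $E_{c/p}$ correspond to the quantum dimensions behind Wenzl's positive Markov traces [We]. The other $E_\xi$ come from the higher Verlinde categories of Benson, Etingof and Ostrik [BEO] and Coulembier [Co], through the alternating powers used in [CEO]. Related finite symmetric and exterior algebras are studied in [CEN]. The link between positive Hurwitz minors and zero-free sectors appears, for polynomials, in [GS, HKK]. The formula for RoCK blocks is due to Leclerc and Miyachi [LM], Chuang and Tan [CT], and, in the generality we need, Turner [Tu].

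Section 2 states the main result, and Section 3 constructs the positive series. Sections 4 to 7 carry out the four steps. Section 8 classifies the extreme polynomial characters of $GL_\infty$ (Theorem 8.2). It also treats the two-sided problem for functions holomorphic on $\mathbf C^*$ (Theorem 8.3). We do not settle the two-sided problem without that hypothesis. Section 9 gives examples.

## 2 Positive series in characteristic $p$

### 2.1 Irreducible and projective characters

We use the notation of [Mcd] for the ring $\Lambda$ of symmetric functions, except that power sums are written $P_k$. For $H\in1+z\mathbf R[[z]]$, let $f\mapsto f[H]$ be the homomorphism sending $h_n$ to the coefficient $[z^n]H$. We put
$$H_a(t)=\sum_{n\ge0}h_{pn+a}[H]\,t^n\quad(0\le a<p),\qquad v=e^{i\pi/p},\qquad \zeta=v^2 .$$

Let $\ell_\lambda$ be the character of the simple $GL_n$-module $L(\lambda)$ in characteristic $p$. For partitions $\lambda$ these characters define a basis of $\Lambda$. Let $\{y_\lambda\}$ be the dual basis, so that
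$$H(z_1)\cdots H(z_n)=\sum_\lambda y_\lambda[H]\,\ell_\lambda(z_1,\dots,z_n).$$
We call $H$ *positive* if $y_\lambda[H]\ge0$ for all $\lambda$. We call it *weakly positive* if this holds for all $p$-restricted $\lambda$. A positive series has non-negative coefficients.

We recall some standard facts [Gr, Do]. For $p$-restricted $\lambda\vdash m$, the $y_\lambda$ are the Frobenius characteristics of the indecomposable projective $\mathbf Z_p\mathfrak S_m$-modules $Y^\lambda$. We call their sums *projective characters*. If $M$ is a polynomial $GL_m$-module of degree $m$, then
$$[M:L(\lambda)]=\dim\operatorname{Hom}_{\mathfrak S_m}(Y^\lambda,M_{(1^m)}).\tag{1}$$
The projective characters span $\mathbf Q[P_k:p\nmid k]$. Hence two series agree on them if and only if their ratio is a series in $z^p$.

If $\kappa$ is a $p$-core, then $s_\kappa$ is projective. If $f$ is projective, so is $s_\mu^\perp f$. Indeed, $\operatorname{Hom}_{\mathfrak S_{|\mu|}}(S^\mu,-)$ takes free modules to free modules.

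Call a real sequence $(a_k)_{p\nmid k}$ *good* if, for every $m$, the function $\sigma\mapsto\prod a_{|c|}$ is a non-negative combination of irreducible Brauer characters of $\mathfrak S_m$. Here $\sigma$ is $p$-regular and the product is over its cycles $c$. By the orthogonality relations, $H$ is weakly positive if and only if $(P_k[H])$ is good. A good sequence satisfies $|a_k|\le a_1^k$. Induction, tensor products and the sign character show that good sequences are closed under sums, termwise products and multiplication by $(-1)^{k-1}$.

**Lemma 2.1** (i) *Positive series are closed under products, coefficientwise limits, and the operations taking $H$ to $H(\beta z)$ with $\beta\ge0$, to $H(z^p)$, and to $H_0$.*

(ii) *If $H$ is weakly positive and $\gamma>0$, then $f[e^{\gamma z}H]>0$ for every non-zero projective character $f$.*

*Proof* — In (i) only the last operation needs an argument. It is the Frobenius contraction of [GK]. Let $M$ be a rational $GL_n$-module, $\delta=(n-1,\dots,0)$ and $St=L((p-1)\delta)$. In terms of Weyl characters,
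$$\operatorname{ch}(St\otimes M)=\sum_\mu\dim M_\mu\ \chi((p-1)\delta+\mu).$$
By the linkage principle, the terms with $\mu\in p\mathbf Z^n$ give the character of a direct summand. Their sum is $\operatorname{ch}St\cdot\sum_\mu\dim M_{p\mu}\,z^{p\mu}$. By Steinberg's theorem, the composition factors of this summand have characters $\operatorname{ch}St\cdot\ell_\nu(z_1^p,\dots,z_n^p)$ (see [Ja]). So $\sum_\mu\dim M_{p\mu}z^\mu$ is a sum of irreducible characters.

For (ii), write $f[e^{\gamma z}H]=\sum_k\frac{\gamma^k}{k!}\,((h_1^\perp)^kf)[H]$. All terms are non-negative, and the one with $k=\deg f$ is positive. □

### 2.2 The polynomials $E_\xi$

For a finite multiset $D$ in $(-1,1)$ and $0\le c\le p-1$, define the multiset
$$\Sigma_c(D)=\{(x+a)/p\ :\ x\in D,\ a=c,\,c-2,\dots,-c\}.$$
Let $\xi\in\mathbf Z[1/p]\cap[0,1)$ have base $p$ expansion $\xi=\sum_{s=1}^nc_sp^{-s}$. Set
$$A_\xi=\Sigma_{c_1}\Sigma_{c_2}\cdots\Sigma_{c_n}(\{0\}),\qquad E_\xi(z)=\prod_{x\in A_\xi}(1+e^{i\pi x}z),\qquad d_\xi=E_\xi'(0).$$
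Thus $A_\xi$ consists of the numbers $\sum_s a_sp^{-s}$ with $a_s\in\{c_s,c_s-2,\dots,-c_s\}$. Its largest element is $\xi$. It follows that a finite multiset is a union of multisets $A_\xi$ in at most one way.

We say that $\xi$ is *restricted* if $c_1\le p-2$, that is, if $\xi<1-1/p$. In that case $E_\xi$ has no zero in the sector
$$S=\{z:|\arg z|\le\pi/p\}.$$
If $c_1=p-1$, then $E_\xi(z)=E_{p\xi-p+1}(z^p)$.

We have $d_\xi=\prod_s\sum_{a_s}\cos(\pi a_s/p^s)$. For restricted $\xi$ the first factor is at least 1. For $s\ge2$ the $s$th factor is at least $(c_s+1)\cos(\pi(p-1)/p^s)$. Hence there is a constant $C$, depending only on $p$, such that
$$d_\xi\le\deg E_\xi\le C\,d_\xi\qquad(\xi\text{ restricted}).\tag{2}$$

### 2.3 The main result

An *elementary function* is a finite or infinite product
$$U(z)=e^{\gamma z}\prod_iE_{\xi_i}(\beta_iz),\qquad \gamma\ge0,\quad\beta_i>0,\quad\xi_i\text{ restricted},\quad\sum_i\beta_id_{\xi_i}<\infty .$$
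By (2), $U$ is entire and $|U(z)|\le\exp(C\,U'(0)|z|)$. It has no zero in $S$. We call the multiset of pairs $(\xi_i,\beta_i)$ its *atoms*.

**Lemma 2.2** *If $U$ and $V$ are elementary and $U/V$ is a series in $z^p$, then they have the same atoms and the same $\gamma$.*

*Proof* — The divisor of $U/V$ is invariant under $z\mapsto\zeta z$ and vanishes on $S$, so it is zero. The zeros on each circle determine the atoms. Then $U/V$ is an invariant function of the form $e^{cz}$, so $c=0$. □

**Theorem 2.3** *A series $H\in1+z\mathbf R[[z]]$ is positive if and only if*
$$H(z)=\prod_{r\ge0}U_r(z^{p^r})$$
*for some sequence of elementary functions $U_r$. This sequence is unique.*

Uniqueness follows by repeated use of Lemma 2.2. The rest of the proof occupies Sections 3 to 7.

## 3 Construction of positive series

We use the following result of [BEO, Co]. For each $s\ge1$ there are a finite symmetric tensor category $\mathrm{Ver}_{p^s}$ and a linear symmetric monoidal functor from tilting $SL_2$-modules to $\mathrm{Ver}_{p^s}$. The image of $T$ has Frobenius–Perron dimension $\operatorname{ch}T(e^{i\pi/p^s})$.

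**Proposition 3.1** *Every $E_\xi$ is positive. So is every product occurring in Theorem 2.3.*

*Proof* — We may assume that $\xi=\sum_{s\le n}c_sp^{-s}$ is restricted. Let $T$ be the outer tensor product of the tilting $SL_2$-modules of dimensions $c_1+1,\dots,c_n+1$. Let $X$ be its image in $\mathcal C=\mathrm{Ver}_p\boxtimes\cdots\boxtimes\mathrm{Ver}_{p^n}$. For $Z\in\mathcal C$, let $\mathsf A^mZ$ be the image of the antisymmetrizer on $Z^{\otimes m}$. Put
$$H(z)=\sum_m\operatorname{FPdim}(\mathsf A^mX)\,z^m .$$
The antisymmetrizer vanishes on $T^{\otimes m}$ for $m>\dim T$. Hence $\deg H\le\deg E_\xi$.

For a vector space $W$, the group $GL(W)$ acts polynomially on $\mathsf A^m(X\otimes W)$. The weight $\mu$ part of $(X\otimes W)^{\otimes m}$ is induced from a Young subgroup, so the weight $\mu$ part of $\mathsf A^m(X\otimes W)$ is $\bigotimes_i\mathsf A^{\mu_i}X$. For each simple object $L$ with projective cover $Q_L$, apply $\operatorname{Hom}(Q_L,-)$ to get a $GL(W)$-module.The sum of the characters of these modules, weighted by $\operatorname{FPdim}L$, is the degree $m$ part of $\prod_iH(z_i)$. So $H$ is positive.

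The part of weight $(1^m)$ is $X^{\otimes m}\otimes\operatorname{sgn}$. For $p$-restricted $\lambda$, formula (1) shows that $y_\lambda[H]$ is the Frobenius–Perron dimension of the image of $\operatorname{Hom}_{\mathfrak S_m}(Y^\lambda,T^{\otimes m}\otimes\operatorname{sgn})$. This is a summand of $T^{\otimes m}$, and its character is $\omega y_\lambda$ evaluated at the weights of $T$. Therefore
$$y_\lambda[H]=(\omega y_\lambda)(e^{i\pi x}:x\in A_\xi)=y_\lambda[E_\xi].$$
So the rational function $H/E_\xi$ is invariant under $z\mapsto\zeta z$. It has no pole in $S$, hence no pole at all. Comparing degrees gives $H=E_\xi$.

The second statement follows from Lemma 2.1, since $E_0=1+z$ and $e^{\gamma z}=\lim(1+\gamma z/N)^N$. □

Put $\psi_\xi(k)=\sum_{x\in A_\xi}e^{i\pi kx}$. Since $P_k[E_\xi]=(-1)^{k-1}\psi_\xi(k)$, the sequence $\psi_\xi$ is good. Multiplying good sequences, we obtain the following.

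**Corollary 3.2** *If $H$ is weakly positive, so is $\prod_{x\in A_\xi}H(e^{i\pi x}z)$.*

## 4 Hurwitz determinants and analytic continuation

### 4.1 Stieltjes functions

**Proposition 4.1** *Let $H=e^{\gamma z}G$, with $G$ weakly positive and $\gamma>0$. For $0\le a<b<p$ there is a non-zero positive measure $\sigma$ with compact support in $[0,\infty)$ such that*
$$H_b(t)/H_a(t)=\int\frac{d\sigma(s)}{1+st}.$$

*Proof* — Put $(m_0,m_1,m_2,\dots)=(-b,-a,p-b,p-a,2p-b,\dots)$ and $\nabla_n=\det(h_{pj-m_i})_{0\le i,j<n}$. By the Jacobi–Trudi identity, $\nabla_n=s_{\kappa/\mu}$, where $\kappa$ and $\mu$ have $\beta$-sets $\{pj+b\}$ and $\{m_i+b\}$. The partition $\kappa$ is a $p$-core. It contains $\mu$ because $m_i\le pi$. Hence $\nabla_n[H]>0$ by Lemma 2.1 (ii). Likewise $h_a[H]>0$, since $(a)$ is a $p$-core.

The rows of $\nabla_n[H]$ are the first $n$ coefficients of $H_b,H_a,tH_b,tH_a,\dots$. Write $H_b/H_a=\sum_n(-1)^nc_nt^n$. Dividing these series by $H_a$ and expanding along the unit rows gives Hurwitz's identities
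$$\nabla_{2n-1}[H]=h_a[H]^{2n-1}\det(c_{i+j})_{0\le i,j<n},\qquad \nabla_{2n}[H]=h_a[H]^{2n}\det(c_{i+j+1})_{0\le i,j<n}.$$
By Stieltjes's theorem [Ak], the $c_n$ are the moments of a measure $\sigma$ on $[0,\infty)$.

The ratio $H_b/H_a$ is unchanged if we replace $H$ by $\exp\sum_{p\nmid k}P_k[H]z^k/k$. This series converges near 0, because $|P_k[H]|\le P_1[H]^k$. So the $c_n$ grow at most exponentially, and $\sigma$ has compact support. □

**Proposition 4.2** *If $H$ is weakly positive, then $\bar H(z)=H(z)/H_0(z^p)$ extends meromorphically to $\mathbf C$.*

*Proof* — Put $R_H(z)=H(\zeta z)/H(z)$. Apply Proposition 4.1 to $e^zH$. It shows that $R_H$ is meromorphic on $\Omega=\{z:z^p\notin(-\infty,-\varepsilon]\}$ for some $\varepsilon>0$.

Let $u=e^{i\pi/p^2}$. By Corollary 3.2 the series $G(z)=H(uz)H(u^{-1}z)$ is weakly positive, so we may assume that $R_G$ is also meromorphic on $\Omega$. The identity
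$$R_H(z)=R_G(u^{-1}z)/R_H(u^{-2}z)$$
continues $R_H$ to $u\Omega\cap u^2\Omega$. This domain and $\Omega$ cover $\mathbf C$. Their intersection is star-shaped, so the two continuations agree. Finally, $p/\bar H(z)=\sum_{a=0}^{p-1}H(\zeta^az)/H(z)$. □

### 4.2 Comparison of values at the $p$th roots

For $0\le\arg z\le\pi/p$ and $1\le j\le p$, put
$$z_j=v^{j-1}z\quad(j\text{ odd}),\qquad z_j=v^{-j}z\quad(j\text{ even}).$$
These are the $p$th roots of $z^p$, listed by decreasing real part. The $p$th roots of any $t\ne0$ form such a set or its complex conjugate.

**Proposition 4.3** *Let $H$ be weakly positive and meromorphic on $\mathbf C$. For $1\le j<p$, the meromorphic function $H(z_{j+1})/H(z_j)$ has modulus at most 1 on $0\le\arg z\le\pi/p$.*

*Proof* — Let $j=1$. By continuity we may replace $H$ by $e^{\gamma z}H$ with $\gamma>0$, and assume that $\theta=\arg z<\pi/p$. Put $f_a=z^aH_a(z^p)/H_0(z^p)$. For $a<b$, let $d=b-a$. By Proposition 4.1, $f_b/f_a$ has an argument
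$$\delta_{ab}\in[d\theta-p\theta,\ d\theta]\subset[\pi d/p-\pi,\ \pi d/p].$$
Therefore
$$\Big|\sum_af_a\Big|^2-\Big|\sum_a\zeta^{-a}f_a\Big|^2=4\sum_{a<b}|f_af_b|\,\sin\frac{\pi d}{p}\,\sin\Big(\frac{\pi d}{p}-\delta_{ab}\Big)\ge0,$$
which is the claim.

For general $j$, apply this to $\prod_{a=0}^{j-1}H(v^{j-1-2a}z)$, which is weakly positive by Corollary 3.2. With $B_j(w)=H(v^jw)/H(v^{-j}w)$, we get $|1/B_j(w)|\le1$ for $-\pi/p\le\arg w\le0$. By complex conjugation, $|B_j(w)|\le1$ for $0\le\arg w\le\pi/p$. The ratio in the statement equals $1/B_j(v^{-1}z)$ for odd $j$, and $B_j(z)$ for even $j$. □

For a real meromorphic function $H$ and $t\ne0$, let $o_1(t),\dots,o_p(t)$ be its orders at the $p$th roots of $t$, listed by decreasing real part. Two roots with the same real part are conjugate, so there is no ambiguity.

**Corollary 4.4** *Under the hypotheses of Proposition 4.3, we have $o_1(t)\le\dots\le o_p(t)$ for all $t\neq0$. Moreover, $B_H(w)=H(vw)/H(v^{-1}w)$ has modulus at most 1 in the upper half-plane and modulus 1 on the real axis.*

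## 5 RoCK blocks and principal minors

Let $g(t)$ be the $p\times p$ matrix over $\Lambda[[t]]$ with entries $g_{ij}=\sum_{n\ge0}h_{pn+j-i}t^n$. Let $\Delta_j$ be its $j$th leading principal minor, and put $\Delta_{-1}=\Delta_0=1$. Since $g(0)$ is unitriangular, $\Delta_j(0)=1$. Define
$$F_j(t)=\frac{\Delta_{j-1}\Delta_{j+1}}{\Delta_j^2}\big((-1)^jt\big)\qquad(0\le j<p).$$
We keep the same notation after specializing at a series $H$. For example, $F_0=H_0$.

Fix $w\geq 0$ and integers $N_1,\dots,N_p$ with $N_j-N_{j+1}\ge2w$ and $N_p\ge w$. For partitions $\lambda^1,\dots,\lambda^p$ of total size at most $w$, let $\kappa[\lambda^1,\dots,\lambda^p]$ be the partition with $\beta$-set
$$\{p(\lambda^j_i+N_j-i)+p-j\ :\ 1\le j\le p,\ 1\le i\le N_j\}.$$
When all the $\lambda^j$ are empty this is a $p$-core $\kappa$. The block of weight $w$ with core $\kappa$ is a RoCK block. We write $\kappa_j[\alpha,\beta]$ when $\lambda^j=\alpha$, $\lambda^{j+1}=\beta$ and the other components are empty.

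We need the following case of the formula for the decomposition numbers of such a block.

**Theorem 5.1** (Turner [Tu, Theorem 132]; see [LM, CT] for $w<p$) *For $1\le j<p$ and $\nu\vdash w$, the symmetric function*
$$\sum_{\alpha,\beta}\langle y_\nu,\,s_{\alpha'}s_\beta\rangle\ s_{\kappa_j[\alpha,\beta]}$$
*is a projective character, namely that of the projective cover of $D^{\kappa_j[\nu',\emptyset]}$.*

**Lemma 5.2** *Let $\theta_j:\Lambda\to\Lambda$ be the ring homomorphism with $\sum_n\theta_j(h_n)t^n=(\Delta_j/\Delta_{j-1})((-1)^{j-1}t)$. Then*
$$s_{\kappa[\lambda^1,\dots,\lambda^p]/\kappa}=\prod_j\theta_j(s_{\lambda^j}).$$

*Proof* — Label the $\beta$-number $pl+p-j$ by $(j,l)$. In the Jacobi–Trudi determinant for this skew shape, the entry in row $(j,l)$ and column $(j',m)$ is $[t^{l-m}]g_{jj'}$.

There is a lower unitriangular matrix $\Gamma$ over $\Lambda[[t]]$ such that $\Gamma g$ is upper triangular, with diagonal entries $\Delta_j/\Delta_{j-1}$. If $(j,l)$ labels a row, then by the choice of the $N_j$ so does every $(i,l')$ with $i<j$ and $0\le l'\le l$. Row operations therefore replace $g$ by $\Gamma g$. After grouping rows and columns by their first label, the matrix is block triangular. The $j$th diagonal block has determinant $s_{\lambda^j}[\Delta_j/\Delta_{j-1}]$.

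It remains to compute the sign of the regrouping. The $\beta$-number $(j,l)$ exceeds exactly $l$ of the $\beta$-numbers with a given first label $i<j$. Comparing rows and columns gives the sign $(-1)^{\sum_j(j-1)|\lambda^j|}$, as required. □

**Proposition 5.3** *If $H$ is weakly positive, then $F_1,\dots,F_{p-1}$ are positive. If $H$ is positive, so is $F_0$.*

*Proof* — Apply $s_\kappa^\perp$ to the character of Theorem 5.1. By Lemma 5.2 we obtain the projective character
$$\sum_{\alpha,\beta}\langle y_\nu,s_{\alpha'}s_\beta\rangle\,\theta_j(s_\alpha)\,\theta_{j+1}(s_\beta).$$
This is the image of $y_\nu$ under the homomorphism sending $\sum h_nt^n$ to
$$\Big(\sum\theta_j(e_n)t^n\Big)\Big(\sum\theta_{j+1}(h_n)t^n\Big)=F_j(t).$$
Specializing at $H$ gives $y_\nu[F_j]\ge0$. The statement about $F_0$ is part of Lemma 2.1. □

## 6 Zeros on a circle

### 6.1 The orders of the minors

For meromorphic $H$ we have $z^{j-i}g_{ij}(z^p)=p^{-1}\sum_a\zeta^{a(i-j)}H(\zeta^az)$. The Cauchy–Binet formula gives
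$$\Delta_j(t)=\sum_Jc_J\prod_{z\in J}H(z),\qquad c_J=p^{-j}\prod_{\{z,z'\}\subset J}|1-z'/z|^2,\tag{3}$$
where $J$ runs over the $j$-element sets of $p$th roots of $t$. We use (3) to define $\Delta_j$ for any function meromorphic on $\mathbf C^*$.

**Lemma 6.1** *Let $H\neq0$ be real and meromorphic on $\mathbf C^*$. Suppose that $o_1(t)\le\dots\le o_p(t)$ for $|t|=r^p$. Then, for some $\gamma>0$, the minors of $e^{\gamma z}H$ satisfy*
$$\operatorname{ord}_t\Delta_j=o_1(t)+\dots+o_j(t)\qquad(|t|=r^p,\ 1\le j\le p).$$

*Proof* — The case $j=p$ is clear, so let $j<p$. By conjugation it suffices to consider $t=z^p$, with $z$ on the arc $|z|=r$, $0\le\arg z\le\pi/p$.

Divide (3) by its term $J=\{z_1,\dots,z_j\}$. By hypothesis all the quotients are holomorphic near the arc. No three of the $z_i$ have the same real part. So as $\gamma\to\infty$, every other quotient tends uniformly to 0, except the one for $\{z_1,\dots,z_{j-1},z_{j+1}\}$. This set also consists of $j$ consecutive roots, so it has the same coefficient $c_J$. We must therefore show that
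$$1+\frac{H(z_{j+1})}{H(z_j)}\,e^{\gamma(z_{j+1}-z_j)}+o(1)\tag{4}$$
has no zero on the arc.

At one endpoint of the arc, $z_j$ and $z_{j+1}$ are conjugate. There the middle term of (4) equals $u_j(\gamma)=\epsilon_je^{\pm i\gamma\omega_j}$, where $|\epsilon_j|=1$ and $\omega_j=2r\sin(j\pi/p)$. For small $\varepsilon>0$, the set of $\gamma$ such that $|1+u_j(\gamma)|<\varepsilon$ for some $j$ has upper density less than 1. Let $\gamma\to\infty$ outside this set.

At angular distance $\delta$ from the endpoint, we have $z_{j+1}-z_j=-\omega_j\sin\delta\pm i\omega_j\cos\delta$. If $\delta\ge\gamma^{-2/3}$, then (4) is $1+o(1)$. Otherwise it is $1+\rho\,u_j(\gamma)+o(1)$ with $0\le\rho\le1$. Since $|1+\rho u_j|\ge|1+u_j|/2\ge\varepsilon/2$, the result follows. □

### 6.2 Admissible multisets

We identify a finite multiset $D$ in $(-1,1)$ with the divisor $\sum_{x\in D}[-re^{i\pi x}]$ on the circle $|z|=r$. We call $D$ *admissible* if, for some $r>0$, it is the divisor on this circle of a positive series that is meromorphic on $\mathbf C$.

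**Lemma 6.2** *Let $H$ be weakly positive and meromorphic on $\mathbf C$. On any circle $|z|=r$, its divisor is the sum of $\Sigma_0(D_0),\dots,\Sigma_{p-2}(D_{p-2})$ and of the $\zeta$-invariant divisor $z\mapsto o_1(z^p)$, where the $D_c$ are admissible.*

*If moreover $H$ is positive, has no pole on the circle, and $H(r)\ne0$, then the invariant divisor is $\Sigma_{p-1}(D_{p-1})$ with $D_{p-1}$ admissible.*

*Proof* — By Corollary 4.4 we may replace $H$ by the function $e^{\gamma z}H$ of Lemma 6.1. Put $o_0=0$. For $|t|=r^p$ we then have
$$\operatorname{ord}_tF_j=(o_{j+1}-o_j)\big((-1)^jt\big).$$
For $j\ge1$ this is non-negative. It vanishes at $t=r^p$, because the $j$th and $(j+1)$th roots of $(-1)^jr^p$ are conjugate. Under the additional hypotheses, both statements hold for $j=0$ too. By Proposition 5.3, the divisor of $F_j$ on $|t|=r^p$ is therefore an admissible multiset. Call it $D_c$, where $c=p-1-j$.

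For $x\in(-1,1)$, the $p$th roots of $(-1)^j(-r^pe^{i\pi x})$ are the numbers $-re^{i\pi(x+a)/p}$ with $a\equiv c\pmod2$. The $p-j$ roots with the smallest real parts are those with $|a|\le c$. The lemma follows from the identity $o_m=\sum_{j<m}(o_{j+1}-o_j)$. □

**Proposition 6.3** *Every admissible multiset is a union of multisets $A_\xi$.*

*Proof* — We argue by induction on $|D|$. If $D$ contains only zeros, it is a union of copies of $A_0$. Otherwise write $D=\bigcup_{c<p}\Sigma_c(D_c)$ by Lemma 6.2, so that $|D|=\sum(c+1)|D_c|$. Note that $\Sigma_c(A_\xi)=A_{(c+\xi)/p}$.

If $D_c\ne\emptyset$ for some $c\ge1$, then all the $D_c$ are smaller than $D$, and we conclude by induction. If not, then $D_0=pD$ is admissible, and we repeat the argument with $D_0$. This can happen only finitely many times, since admissible multisets lie in $(-1,1)$. □

### 6.3 The first factor

**Proposition 6.4** *If $H$ is weakly positive, then $H(z)=U(z)h(z^p)$, where $U$ is elementary and $h$ is a formal power series.*

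*Proof* — By Proposition 4.2 we may assume that $H$ is meromorphic on $\mathbf C$. By Lemma 6.2 and Proposition 6.3, there are pairs $(\xi_i,\beta_i)$, with $\xi_i$ restricted, such that the divisor of $H$ is the sum of those of the $E_{\xi_i}(\beta_iz)$ and of a $\zeta$-invariant divisor.

By Corollary 4.4, $B_H$ is an inner function in the upper half-plane. It is meromorphic on $\mathbf C$, and $B_H(0)=1$. Its canonical factorization [Ga, Ch. II] is therefore
$$B_H(w)=e^{iaw}\prod_n\frac{1-w/w_n}{1-w/\bar w_n},\qquad a\ge0,\quad \operatorname{Im}w_n>0,\quad\sum_n\frac{\operatorname{Im}w_n}{|w_n|^2}<\infty .$$
For the same reason, each $B_{E_\xi}$ is a finite product of such factors. Its derivative at 0 is $2i\sin(\pi/p)\,d_\xi$. An invariant divisor contributes nothing to $B_H$. So comparing divisors gives
$$B_H(w)=e^{iaw}\prod_iB_{E_{\xi_i}}(\beta_iw),\qquad\sum_i\beta_id_{\xi_i}<\infty .$$
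Let $U$ be the elementary function with these atoms and with $\gamma=a/(2\sin(\pi/p))$. Then $B_U=B_H$, which means that $H/U$ is $\zeta$-invariant. □

## 7 A tensor product theorem

### 7.1 The Steinberg component of an elementary function

For an elementary function $U$ and $\gamma>0$, put $K_\gamma=(e^{\gamma z}U)_0$.

**Lemma 7.1** *Each $K_\gamma$ is an elementary function of the form $\prod_i(1+b_it)$. There is a $\gamma>0$ such that $K_\gamma$ and $K_1$ have no common zero.*

*Proof* — Suppose that $K_\gamma(t_0)=0$ with $t_0\notin(-\infty,0)$. By Propositions 3.1 and 4.1, the ratios $(e^{\gamma z}U)_b/K_\gamma$ are holomorphic at $t_0$. Hence $U$ vanishes at every $p$th root of $t_0$. This is impossible, since one of these roots lies in $S$.

So all zeros of $K_\gamma$ are negative. As $K_\gamma$ is entire of order at most $1/p$, Hadamard's theorem gives $K_\gamma=\prod(1+b_it)$ with $b_i>0$ and $\sum b_i<\infty$.

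For each zero $t_0$ of $K_1$, the function
$$\gamma\mapsto K_\gamma(t_0)=p^{-1}\sum_{z^p=t_0}U(z)e^{\gamma z}$$
is entire and not identically zero. So only countably many values of $\gamma$ are excluded. □

### 7.2 Proof of Theorem 2.3

Say that a series has *depth $r$* if it can be written $\prod_{s<r}U_s(z^{p^s})\cdot f(z^{p^r})$ with the $U_s$ elementary. By Proposition 3.1 and Lemma 2.2, it remains to show that every positive series has depth $r$ for all $r\ge1$. For $r=1$ this is Proposition 6.4.

Assume the statement for $r$. Let $H$ be positive, and write $H(z)=U(z)h(z^p)$. By Lemma 2.1, the series
$$(e^{\gamma z}H)_0=K_\gamma\,h$$
is positive, so it has depth $r$. Write $K_\gamma(t)h(t)=V_\gamma(t)f_\gamma(t^p)$, where $V_\gamma$ is elementary and $f_\gamma$ has depth $r-1$.

Choose $\gamma$ as in Lemma 7.1. The functions $K_\gamma V_1$ and $K_1V_\gamma$ are elementary, and their ratio is a series in $t^p$. By Lemma 2.2 they have the same atoms. No atom of $K_1$ is an atom of $K_\gamma$. So all atoms of $K_1$ occur in $V_1$, with at least the same multiplicities, and $V_1/K_1$ is elementary. Therefore
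$$h(t)=(V_1/K_1)(t)\,f_1(t^p)$$
has depth $r$, and $H$ has depth $r+1$. □

## 8 Characters of $GL_\infty$

### 8.1 Polynomial characters

A *Brauer character* of $GL_\infty$ is a sequence of functions $\chi_n$ on the compact tori $|z_1|=\dots=|z_n|=1$ with the following two properties.

- Each $\chi_n$ is a countable convex combination of the functions $\ell_\lambda/\dim L(\lambda)$, where $\lambda\in\mathbf Z^n$ is dominant.
- We have $\chi_{n+1}(z_1,\dots,z_n,1)=\chi_n(z_1,\dots,z_n)$.

We call it *polynomial* if only partitions $\lambda$ occur. The following lemma is proved as in characteristic 0 [Vo].

**Lemma 8.1** *A Brauer character is extreme if and only if $\chi_n=\Phi(z_1)\cdots\Phi(z_n)$ for all $n$, where $\Phi=\chi_1$.*

*Proof* — Write $\chi_{n+1}(z_0,z)=\sum_mz_0^m\chi^{(m)}_n(z)$. Restriction to $GL_1\times GL_n$ shows that each $\chi^{(m)}$ is a non-negative multiple of a Brauer character. Their sum is $\chi$. If $\chi$ is extreme, each of them is proportional to $\chi$, which gives the product formula.

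Conversely, a Brauer character is the Fourier transform of an exchangeable probability measure on $\mathbf Z^\infty$. Product measures are extreme among these, by de Finetti's theorem. □

**Theorem 8.2** *The extreme polynomial Brauer characters of $GL_\infty$ are the products $\prod_i\Phi(z_i)$ with*
$$\Phi(z)=z^m\prod_{r\ge0}\frac{U_r(z^{p^r})}{U_r(1)},$$
*where $m\ge0$, the $U_r$ are elementary, and $\sum_rU_r'(0)<\infty$. These data are unique.*

*Proof* — Write $\Phi=cz^mH$ with $H(0)=1$. Tensoring with the determinant permutes the simple modules. So $\Phi$ defines a character if and only if $H$ is positive and $H(1)=1/c<\infty$. Now apply Theorem 2.3, together with the inequalities $1+U'(0)\le U(1)\le\exp(C\,U'(0))$. □

### 8.2 Rational characters

Call a non-zero holomorphic function $\Phi$ on $\mathbf C^*$ *positive* if $\prod_i\Phi(z_i)/\Phi(1)$ is a Brauer character. Such a function has non-negative Laurent coefficients. As in Lemma 2.1, these functions are closed under products and rescaling, and under $\Phi\mapsto\Phi_0$ when $\Phi_0\neq0$.

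**Theorem 8.3** *The positive holomorphic functions on $\mathbf C^*$ are the functions $c\,z^mH^+(z)H^-(1/z)$, where $c>0$, $m\in\mathbf Z$, and $H^\pm$ are entire functions of the form given in Theorem 2.3.*

*Proof* — These functions are positive by Proposition 3.1. Conversely, let $\Phi$ be positive. For $p\nmid k$ put
$$N_k\Phi(t)=\prod_{z^k=(-1)^{k-1}t}\Phi(z).$$
The operator $N_k$ is multiplicative. It sends $z$ to $t$, and $1+xz$ to $1+x^kt$.

*Step 1: weight spaces.* For $j\in\mathbf Z$, the group $\mathfrak S_n$ acts on the weight space $L(\lambda)_{(j^n)}$. Its Brauer character at a $p$-regular $\sigma$ is the coefficient of $(u_1\cdots u_n)^j$ in $\ell_\lambda$, evaluated at the eigenvalues of $\sigma\cdot\operatorname{diag}(u)$. Summing over $\lambda$, and twisting by $\operatorname{sgn}^j$, we see that the sequence $([t^j]N_k\Phi)_k$ is good. By Proposition 6.4, applied after a further sign twist,
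$$[t^j]N_k\Phi=\gamma\,\delta_{k1}+\sum_{(\xi,\beta)\in\mathcal A_j(\Phi)}\beta^k\psi_\xi(k)\qquad(p\nmid k),\tag{5}$$
for some $\gamma\ge0$ and some summable multiset $\mathcal A_j(\Phi)$ of atoms.

We shall use the following remark. Suppose that a summable signed multiset of complex numbers has power sums $a_k=O(\theta^k)$ for $p\nmid k$. Then its part of modulus greater than $\theta$ is $\zeta$-invariant. Indeed, $\sum_k(1-\zeta^k)a_kz^k$ has no pole in $|z|<1/\theta$.

*Step 2: the zeros on a circle.* We show, by induction on $|D|$ and for all $\Phi$ at once, that the divisor $D$ of $\Phi$ on a circle is a union of multisets $A_\xi$. After rescaling, the circle is $|z|=1$. Near it,
$$\Phi=c\,z^je^{f(z)}\prod_{x\in D}(1+e^{i\pi x}z),$$
where $c>0$ and $f$ is holomorphic with zero constant term. On $|t|=1$ we have $N_k(e^f)=1+O(\theta^k)$ for some $\theta<1$. Hence
$$[t^{j+1}]N_k\Phi=c^k\Big(\sum_{x\in D}e^{i\pi kx}+O(\theta^k)\Big).$$
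Compare this with (5). It shows that $D$ is the sum of some $A_\xi$ with $\xi$ restricted and of an invariant divisor. The latter is effective, as one sees on the sector $S$.

Corollary 4.4 applies to each $E_\xi$, so the hypothesis of Lemma 6.1 holds for $\Phi$. That lemma shows that the invariant divisor is $\Sigma_{p-1}(D')$, where $D'$ is the divisor of $(e^{\gamma z}\Phi)_0$ on the unit circle for a suitable $\gamma$. Since $|D'|\le|D|/p$, we conclude by induction.

*Step 3: convergence.* By Step 2, the zeros of $\Phi$ are those of a family of factors $E_\xi(\beta z)$ with $\beta\le1$ and $E_\xi(\beta/z)$ with $\beta<1$. For $R>1$, let $\Phi_R$ be $cz^m$ times the product of the factors with $\beta>1/R$. Choose $c>0$ and $m$ so that $\log(\Phi/\Phi_R)$ is holomorphic on $1/R<|z|<R$ with zero constant term. They do not depend on $R$. As in Step 2,
$$[t^j]N_k\Phi-[t^j]N_k\Phi_R=O((c\theta)^k)\qquad\text{for all }\theta>1/R.$$
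So $\mathcal A_j(\Phi)$ and $\mathcal A_j(\Phi_R)$ have the same atoms with $\beta>c/R$.

Including one more factor adds a good sequence to $[t^j]N_k\Phi_R$. Hence $\mathcal A_j(\Phi_R)$ increases with $R$, and its union is $\mathcal A_j(\Phi)$. For $\Phi_R$ the left side of (5) is a finite sum of $k$th powers, so the remark of Step 1 shows that its $\gamma$ is zero.

Taking $k=1$, we find that the coefficients of $\Phi_R$ increase with $R$ and are bounded by those of $\Phi$. Thus $\Phi_R$ converges on $\mathbf C^*$ to a function $\Phi_\infty$ with the same zeros as $\Phi$. By (5), $N_k\Phi_\infty=N_k\Phi$ for every $k\ge2$ prime to $p$. So no exponent of $\log(\Phi/\Phi_\infty)$ is divisible by such a $k$, that is,
$$\Phi=\Phi_\infty\exp\sum_{r\ge0}\big(\gamma_r^+z^{p^r}+\gamma_r^-z^{-p^r}\big).$$
Write each factor of $\Phi_\infty$ as $E_\xi(\beta z^{\pm p^r})$ with $\xi$ restricted, and call $r$ its level. Since $E_\xi(\beta)\ge1+\beta d_\xi$ and $\Phi_\infty(1)<\infty$, the factors of a given level and sign form an elementary function of $z^{\pm p^r}$.

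*Step 4: signs.* Let $\eta$ be a primitive $p^{r+1}$th root of unity. For $x>0$ we have $|\Phi(\eta x)|\le\Phi(x)$, and all factors of level greater than $r$ cancel in this inequality. The product $f$ of the factors of level at most $r$ in positive powers of $z$ satisfies $\log\max_{|z|=x}|f|=o(x^{p^r})$. By the minimum modulus theorem [Le, Ch. I], $\log|f(\eta x)|\ge-o(x^{p^r})$ along some sequence $x\to\infty$. Along this sequence,
$$\gamma_r^+\big(\operatorname{Re}\eta^{p^r}-1\big)\,x^{p^r}\le o(x^{p^r}).$$
Hence $\gamma_r^+\ge0$. By symmetry $\gamma_r^-\ge0$. □

## 9 Examples

The table gives the first restricted polynomials $E_\xi$, with the notation $Q_x=1+2\cos(\pi x)z+z^2$.

| $p$ | $\xi$ | $E_\xi$ |
|---|---|---|
| any | $0$ | $1+z$ |
| 2 | $1/4$ | $Q_{1/4}$ |
| 2 | $1/8$ | $Q_{1/8}$ |
| 2 | $3/8$ | $Q_{1/8}\,Q_{3/8}$ |
| 3 | $1/3$ | $Q_{1/3}$ |
| 3 | $1/9$ | $Q_{1/9}$ |
| 3 | $2/9$ | $(1+z)\,Q_{2/9}$ |
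| 3 | $4/9$ | $Q_{2/9}\,Q_{4/9}$ |

**Example 9.1** We have $E_{(p-2)/p}=1+z+\dots+z^{p-1}$. The poles in Edrei's theorem are therefore accounted for by the identity
$$\frac1{1-\alpha z}=\prod_{r\ge0}E_{(p-2)/p}\big(\alpha^{p^r}z^{p^r}\big).$$
By Theorem 2.3, the parameters $\alpha^{p^r}$ can be replaced by arbitrary non-negative numbers without losing positivity. In particular there are positive series with radius of convergence zero. ◇

**Example 9.2** The polynomial $1+az+z^2$ is positive if and only if $a\ge2$, or $a=2\cos(\pi/p^s)$ for some $s\ge1$. In characteristic 0 only the first range occurs. ◇

**Example 9.3** The function
$$\Phi(z)=\prod_{r\ge1}\frac{r^2+z^{p^r}}{r^2+1}$$
defines an extreme polynomial Brauer character of $GL_\infty$. Its coefficients form a probability distribution with infinite mean, so $\Phi$ is not analytic at $z=1$. In characteristic 0, every extreme character is analytic in a neighbourhood of the unit circle. ◇
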